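\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[text={33pc,605pt},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\me}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\apar}{\alpha_{\mathrm{par}}}
\newcommand{\aell}{\alpha_{\mathrm{ell}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The Optimal Exponent in Nash's Theorem]{The Optimal Exponent in Nash's Theorem as a Function of Dimension and Ellipticity}
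\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider parabolic equations in divergence form on $\R^d$ with a measurable symmetric coefficient matrix whose eigenvalues lie in $[K^{-1},K]$. For all $d\geq2$ and $K\geq1$ we show that the best H\"older exponent $\alpha$ of solutions satisfies $\log(1/\alpha)\simeq\sqrt m+m$, where $m=d(K-1)^2/K$ and the implied constants are absolute. The same holds for elliptic equations when $d\geq3$. In particular the exponent is exponentially small in $d$ for every $K>1$, and the parabolic exponent is exponentially small in $K$ already in the plane. For $d=1$ the exponent is identified exactly. The lower bound comes from Davies' perturbation method with Gaussian weights.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns weak solutions of
\begin{equation}\label{eq:pde}
\partial_tu=\nabla\cdot\big(a(t,x)\nabla u\big)
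\end{equation}
in open subsets of $\R\times\R^d$. Only the following is required of the coefficients.

\begin{assumption}\label{ass}
The matrix field $a$ is measurable and symmetric, and for a given $K\geq1$,
\[
K^{-1}|\xi|^2\leq\xi\cdot a(t,x)\xi\leq K|\xi|^2\qquad\text{for all }t,\,x,\,\xi.
\]
\end{assumption}

A linear change of time brings general bounds $\lambda\leq a\leq\Lambda$ into this form, with $K=\sqrt{\Lambda/\lambda}$. Let $\apar(d,K)$ be the supremum of all $\alpha\in[0,1]$ such that, whenever Assumption~\ref{ass} holds, every weak solution of \eqref{eq:pde} is locally $\alpha$-H\"older continuous for the distance $|x-y|+|t-s|^{1/2}$. Define $\aell(d,K)$ in the same way for the equation $\nabla\cdot(a(x)\nabla u)=0$. Then $\apar\leq\aell$, and both numbers are positive by the theorems of Nash \cite{Nas58} and De Giorgi \cite{DG57}. The question of their true size goes back to Nash's paper.

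The Harnack inequalities of Moser \cite{Mos71} and Bombieri and Giusti \cite{BG72} bound both exponents below by $\exp(-C_dK)$. The constant in Moser's argument was computed in \cite{BDNS}, and the resulting $C_d$ grows at least exponentially with $d$. See also \cite{AK26} for explicit elliptic constants, and \cite{AADKM,AAKT} for recent extensions to coarse-grained ellipticity. For elliptic equations in the plane much more is true: $\aell(2,K)=1/K$, by work of Morrey \cite{Mor38} and Piccinini and Spagnolo \cite{PS72}. A conjecture often attributed to De Giorgi predicted algebraic dependence on $K$ in higher dimensions as well. It was recently disproved by Guerra \cite{Gue26}, who constructed elliptic solutions with exponent $\exp(-c_dK)$ for each $d\geq3$.

These results give the order of $\log(1/\apar)$ when $d\geq3$ is fixed and $K$ is large. They do not decide whether Nash's exponent is algebraic in $K$ for $d=1,2$. Nor do they determine how either exponent depends on $d$, or how close to $1$ the constant $K$ must be for an exponent independent of $d$. We answer these questions. The answer is governed by the single parameter
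\begin{equation}\label{eq:m}
m:=d\,h,\qquad\text{where}\quad h:=\frac{(K-1)^2}{K}.
\end{equation}
We begin with the lower bound, which is established in Section~\ref{sec:davies}.

\begin{theorem}\label{thm:lower}
Let $d\geq1$ and $K\geq1$. Then
\begin{enumerate}[(i)]
\item $\apar(d,K)\geq\me^{-29dK}$;
\item $\apar(d,K)\geq\me^{-7-8m}$ if $K\leq5/4$;
\item $\apar(d,K)\geq1-4\sqrt m$ if $m\leq1/64$.
\end{enumerate}
Consequently $\apar(d,K)\geq\exp\big(-725(\sqrt m+m)\big)$ in all cases.
\end{theorem}

The proof follows the scheme that Taylor \cite{Tay21} uses for off-diagonal heat kernel bounds in a degenerate environment, which is Davies' perturbation method \cite{Dav87} combined with Moser iteration. One multiplies the solution by $\me^\psi$, iterates an energy estimate for the powers of the product, and chooses $\psi$ at the end. Here the scheme is used to bound solutions from below. We take $\psi$ quadratic and time dependent, so that the $L^q$ norm of $\me^\psi u$ is a Gaussian $L^q$ norm of $u$, and we let $q$ pass through $0$ to $-\infty$. As in \cite{Gro75,Dav87} the exponent $q$ moves continuously, driven by a logarithmic Sobolev inequality. No cut-off functions or covering arguments enter the exponent, and this is why the dependence on $d$ comes out correctly.

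Several other ingredients are borrowed. Gaussian weights appear in \cite{Nas58,Aro68}, and the use of exponents $q$ of order $1/K$ comes from \cite{BG72,Mos71}. For the heat equation, Proposition~\ref{prop:hyper} below is a weak form of the hypercontractive and reverse hypercontractive inequalities of Nelson \cite{Nel73} and Borell \cite{Bor82}.

The next theorem, proved in Section~\ref{sec:upper}, shows that the lower bound has the right form over the whole range of parameters.

\begin{theorem}\label{thm:upper}
There is an absolute constant $c_1>0$ such that, for all $K\geq1$,
\begin{align*}
\apar(d,K)&\leq\exp\big(-c_1(\sqrt m+m)\big)\qquad\text{if }d\geq2,\\
\aell(d,K)&\leq\exp\big(-c_1(\sqrt m+m)\big)\qquad\text{if }d\geq3.
\end{align*}
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item Together the two theorems give $\log(1/\apar)\simeq\sqrt m+m$ for $d\geq2$, and the same for $\aell$ when $d\geq3$. For $K\geq2$ this quantity is of order $dK$. We have not optimised the numerical constants, and we do not determine the exact exponent for $d\geq2$.
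\item As $d\to\infty$, either exponent stays away from $0$ if and only if $K-1=O(d^{-1/2})$. It tends to $1$ if and only if $K-1=o(d^{-1/2})$.
\item In the plane we obtain $\apar(2,K)\leq\me^{-K/64}$ for $K\geq64$. So the identity $\aell(2,K)=1/K$ has no parabolic analogue with any power of $K$.
\item For fixed $d\geq3$ and large $K$, exponential smallness is the theorem of \cite{Gue26}, and we claim no novelty for it. We give a self-contained example because bounds uniform in $d$ and valid down to $K=1$ are needed.
\end{enumerate}
\end{remark}

It remains to treat $d=1$. Put $\mathcal M(z):=\max\{Kz,K^{-1}z\}$. By \cite{KPV91}, or \cite[Theorem~1.1]{AT10}, there is a unique $\beta=\beta(K)>0$ for which Barenblatt's equation $\partial_\tau\Phi=\mathcal M(\partial_x^2\Phi)$ has a solution of the form
\begin{equation}\label{eq:barenblatt}
\Phi(\tau,x)=\tau^{-\beta/2}F(x/\sqrt\tau),\qquad\tau>0,\ x\in\R,
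\end{equation}
with $F$ positive and bounded above by a Gaussian.

\begin{theorem}\label{thm:line}
For every $K\geq1$ we have $\apar(1,K)=\beta(K)\geq K^{-2}$.
\end{theorem}

\begin{remark}
Thus Nash's exponent is bounded below by a power of $K$ exactly when $d=1$. The number $\beta(K)$ also governs the small ball probabilities of martingales with controlled volatility, a problem studied by McNamara \cite{McN85}. Theorem~\ref{thm:line} follows from a short duality argument between that problem and \eqref{eq:pde}.
\end{remark}

\noindent\textbf{Notation and Outline.}
The letters $c,c_i$ stand for absolute positive constants, and $\simeq$ means comparability up to such constants. The letter $C$ stands for a constant that may depend on $d$ and $K$; it never affects an exponent. We write $B(x,r)$ for the closed ball, $Q_r:=(-r^2,0]\times B(0,r)$ and $u_t:=u(t,\cdot)$. For $v>0$ and $q\neq0$, set
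\[
\gamma_v(x):=(2\pi v)^{-d/2}\me^{-|x|^2/(2v)},\qquad
\norm f_{q,v}:=\Big(\int_{\R^d}|f|^q\gamma_v\,dx\Big)^{1/q},
\]
and let $\norm f_{0,v}:=\exp\int\log|f|\,\gamma_v\,dx$. These quantities are nondecreasing in $q$. We also write $\gamma_v$ for the measure $\gamma_v\,dx$. Sections~\ref{sec:davies}, \ref{sec:upper} and \ref{sec:line} contain the proofs of Theorems~\ref{thm:lower}, \ref{thm:upper} and \ref{thm:line} respectively.

\section{Davies' Method with Gaussian Weights}\label{sec:davies}

In this section $a$ is defined on $\R\times\R^d$ and satisfies Assumption~\ref{ass}. This class of coefficients is invariant under translations and parabolic dilations. We use the following classical facts \cite{Nas58,Mos64,Aro68}, in which the constants depend on $d$ and $K$. Weak solutions are continuous, and $\sup_{Q_{1/2}}|u|\leq C\norm u_{L^2(Q_{3/4})}$. For bounded $f$ there is a unique bounded solution $u_t=P_{s,t}f$, $t\geq s$, with $u_s=f$. The operator $P_{s,t}$ has a nonnegative kernel of total mass one, which is at most
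\begin{equation}\label{eq:aronson}
C(t-s)^{-d/2}\exp\Big(-\frac{|x-y|^2}{C(t-s)}\Big).
\end{equation}
We also use the Gaussian Poincar\'e inequality $\operatorname{Var}_{\gamma_v}(f)\leq v\norm{\nabla f}_{2,v}^2$, and the logarithmic Sobolev inequality \cite{Gro75}: for a probability density $\nu$,
\begin{equation}\label{eq:lsi}
\int\nu\log\frac{\nu}{\gamma_v}\,dx\leq\frac v2\int\nu\,\Big|\nabla\log\frac\nu{\gamma_v}\Big|^2dx.
\end{equation}

\subsection{Energy Identity for the Perturbed Solution}

Let $u_t=P_{s,t}f$, where $f$ is bounded and $\inf f>0$. Let $q=q(t)$ and $v=v(t)>0$ be $C^1$ functions, and define
\[
N(t):=\log\norm{u_t}_{q(t),v(t)}.
\]
Up to normalisation, $\me^N$ is the Lebesgue $L^q$ norm of $\me^\psi u_t$ with $\psi=-|x|^2/(2qv)$. The function $N$ is continuous, also at times where $q=0$. Let $\av{\cdot}$ denote the average for the probability density $\nu$ proportional to $u_t^q\gamma_v$, and put
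\begin{gather*}
\xi:=\nabla\log u_t,\qquad g:=\nabla\log\gamma_v=-x/v,\\
X:=\av{|\xi|^2},\qquad G:=\av{|g|^2},\qquad\mathcal H:=\av{\log(\nu/\gamma_v)}.
\end{gather*}

\begin{lemma}\label{lem:identity}
On intervals where $q\neq0$, the function $N$ is locally absolutely continuous and, for almost every $t$,
\begin{equation}\label{eq:identity}
\dot N=(1-q)\av{\xi\cdot a\xi}-\av{g\cdot a\xi}-\frac{\dot v}2\av{g\cdot\xi}+\frac{\dot q}{q^2}\,\mathcal H.
\end{equation}
\end{lemma}

\begin{proof}
By Caccioppoli's inequality, the integral of $|\nabla u|^2$ over a unit ball and a bounded time interval is bounded uniformly in the centre of the ball. Since $u$ takes values in a compact subset of $(0,\infty)$, the usual chain rule for weak solutions applies to $Z:=\int u^q\gamma_v\,dx$. The time dependence of $u$ contributes
\[
-q\int\nabla(u^{q-1}\gamma_v)\cdot a\nabla u\,dx=-qZ\av{((q-1)\xi+g)\cdot a\xi}
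\]
to $\dot Z$. As $\partial_v\gamma_v=\frac12\Delta\gamma_v$, the time dependence of $v$ contributes $-\frac12\dot v\,qZ\av{g\cdot\xi}$. Finally, $\partial_q(q^{-1}\log Z)=q^{-2}(\av{q\log u}-\log Z)=q^{-2}\mathcal H$.
\end{proof}

The dimension enters the iteration only through the next lemma.

\begin{lemma}\label{lem:gauss}
For almost every $t$ and every $\kappa\geq1$,
\begin{gather}
q\av{g\cdot\xi}=\frac dv-G,\qquad G\leq\frac{2d}v+q^2X,\label{eq:G}\\
\mathcal H\leq\frac{vq^2}{2\kappa}X+\frac v2\Big(1-\frac1\kappa\Big)G+\frac d2\log\kappa.\label{eq:H}
\end{gather}
\end{lemma}

\begin{proof}
Since $\nabla\log\nu=q\xi+g$ and $\nabla\cdot g=-d/v$, the identity in \eqref{eq:G} says that $\int\nabla\cdot(g\nu)\,dx=0$. The inequality in \eqref{eq:G} follows from $|q\av{g\cdot\xi}|\leq\frac12(G+q^2X)$. Next,
\[
\mathcal H=\av{\log(\nu/\gamma_{v/\kappa})}+\frac d2\log\kappa-\frac{(\kappa-1)v}2\,G.
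\]
By \eqref{eq:lsi} for $\gamma_{v/\kappa}$, and since $-q\av{g\cdot\xi}\leq G$, the first term on the right is at most
\[
\frac v{2\kappa}\av{|q\xi-(\kappa-1)g|^2}\leq\frac v{2\kappa}\big(q^2X+(\kappa^2-1)G\big).
\]
This gives \eqref{eq:H}.
\end{proof}

\subsection{Maximal and Weak Harnack Inequalities}

Our first choice of $q$ and $v$ works for every $K$.

\begin{proposition}\label{prop:harnack}
Let $P:=P_{-5,0}$ and $\sigma:=20K(8K+3)\leq220K^2$. For bounded $f$,
\begin{align}
|Pf(0)|&\leq\me^{10dK}\norm f_{2,\sigma},\label{eq:max}\\
Pf(0)&\geq\me^{-14dK}\norm f_{1/(4K),\,2}\qquad\text{if }f\geq0.\label{eq:weak}
\end{align}
\end{proposition}

\begin{proof}
Replacing $f$ by $|f|+\eps$ and letting $\eps\downarrow0$, we may assume $\inf f>0$. Since $|g\cdot a\xi|\leq\frac14\xi\cdot a\xi+K|g|^2$, we have
\begin{equation}\label{eq:young}
-|q-1|\av{\xi\cdot a\xi}+|\av{g\cdot a\xi}|\leq-\frac X{4K}+KG\qquad\text{if }|q-1|\geq\tfrac12.
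\end{equation}
For $t\in[-1,0)$ choose
\[
p:=|t|^{-1/3},\qquad v:=\frac{p+3}{2p^2},\qquad q:=\pm\frac p{4K},
\]
where the plus sign is used only when $p\geq8K$. Direct computation gives $\dot p=p^4/3$ and
\begin{equation}\label{eq:schedule}
-\dot v=\frac p2+\frac{v\dot p}p,\qquad v\dot p\leq2p^3,\qquad\frac{|\dot v|}v\leq\frac{2\dot p}p.
\end{equation}
Insert \eqref{eq:young}, the identity in \eqref{eq:G}, and \eqref{eq:H} with $\kappa=p^3$ into \eqref{eq:identity}. For either sign this yields
\[
\pm\dot N\leq-\frac X{4K}+KG+\frac{2K|\dot v|}p\Big(\frac dv-G\Big)
+\frac{4K\dot p}{p^2}\Big(\frac{vX}{32K^2p}+\frac v2G+\frac{3d}2\log p\Big).
\]
By \eqref{eq:schedule}, the coefficient of $G$ vanishes, the coefficient of $X$ is nonpositive, and
\begin{equation}\label{eq:loss}
\pm\dot N\leq dK\,(4+6\log p)\,\frac{\dot p}{p^2}.
\end{equation}
The integral of the right-hand side over $[-1,0)$ is $10dK$.

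As $t\uparrow0$ we have $v\to0$, so $\norm{u_t}_{1,v}\to u(0,0)$. With the plus sign $\me^{N(t)}\geq\norm{u_t}_{1,v}$. Integrating \eqref{eq:loss} from $t_0:=-(8K)^{-3}$, where $q=2$, gives $u(0,0)\leq\me^{10dK}\norm{u_{t_0}}_{2,v(t_0)}$ for solutions started at time $t_0$. Since $5v(t_0)/|t_0|=\sigma$, a parabolic dilation turns this into \eqref{eq:max}.

Now let $u_t=P_{-5,t}f$. With the minus sign $\me^{N(t)}\leq\norm{u_t}_{1,v}$, so
\begin{equation}\label{eq:negative}
u(0,0)\geq\me^{-10dK}\norm{u_{-1}}_{-1/(4K),\,2}.
\end{equation}
On $[-5,-1]$ take $v=2$ and $q=-(t+3)/(8K)$, which decreases from $1/(4K)$ to $-1/(4K)$. By \eqref{eq:young}, \eqref{eq:G} and \eqref{eq:H} with $\kappa=1$,
\[
\dot N\geq\frac X{4K}-K(d+q^2X)-\frac X{8K}\geq-dK.
\]
As $N$ is continuous at $t=-3$, we get $N(-1)\geq N(-5)-4dK$. Together with \eqref{eq:negative} this proves \eqref{eq:weak}.
\end{proof}

\subsection{Coefficients Close to the Identity}

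When $K$ is close to $1$, a loss of order $d$ is too large. We then take $v=2|t|$, so that the weight solves the backward heat equation. The two middle terms of \eqref{eq:identity} combine to $-\av{g\cdot(a-I)\xi}$. Every $\mu\in[K^{-1},K]$ satisfies $(\mu-1)^2\leq h\mu$, and hence
\begin{equation}\label{eq:h}
|(a-I)\xi|^2\leq h\,\xi\cdot a\xi.
\end{equation}

\begin{proposition}\label{prop:hyper}
Let $K\leq5/4$ and $p\geq2$. Put $\tau:=(2p+2)^{-3}$ and $P:=P_{-1,-\tau}$. For bounded $f$,
\begin{align}
\norm{Pf}_{p,2\tau}&\leq\me^{3m}\norm f_{2,2},\label{eq:hyper}\\
\norm{Pf}_{-p,2\tau}&\geq\me^{-6m}\norm f_{1/2,\,2}\qquad\text{if }f\geq0.\label{eq:reverse}
\end{align}
\end{proposition}

\begin{proof}
Again we may assume $\inf f>0$. Take $v=2|t|$ and $q=1\pm\ell$, where $\ell=|t|^{-1/3}$ for the plus sign and $\ell=\frac12|t|^{-1/3}$ for the minus sign. In both cases $|q|\leq2\ell$ and $\dot\ell=2\ell/(3v)$. Write $Y:=\av{\xi\cdot a\xi}$, so that $X\leq KY$. By \eqref{eq:h}, \eqref{eq:G} and $hK\leq1/16$,
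\[
|\av{g\cdot(a-I)\xi}|\leq\frac\ell4Y+\frac h\ell G
\leq\frac\ell4Y+\frac m{\ell|t|}+4hK\ell Y\leq\frac\ell2Y+\frac m{\ell|t|}.
\]
By \eqref{eq:H} with $\kappa=1$ we have $\dot\ell\,\mathcal H/q^2\leq\ell X/3\leq\ell Y/2$. So \eqref{eq:identity} gives
\[
\pm\dot N\leq\frac m{\ell|t|}.
\]
The integral of the right-hand side over $[-1,0)$ is $3m$ for the plus sign and $6m$ for the minus sign. Between the times $-1$ and $-\tau$, the exponent $q$ moves from $2$ to $2p+3$ in the first case, and from $1/2$ to $-p$ in the second.
\end{proof}

\subsection{Lower Bound on the Exponent}

The following lemma reduces Theorem~\ref{thm:lower} to a decay estimate for global solutions.

\begin{lemma}\label{lem:local}
Let $\alpha\in(0,1]$. Suppose that for all $a$ satisfying Assumption~\ref{ass}, all bounded $f$ and all $t\in[-1,0)$,
\begin{equation}\label{eq:decay}
\inf_{b\in\R}\norm{P_{-1,t}f-b}_{2,2|t|}\leq C|t|^{\alpha/2}\norm f_\infty.
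\end{equation}
Then $\apar(d,K)\geq\alpha$.
\end{lemma}

\begin{proof}
Let $w_t=P_{-1,t}f$ with $\norm f_\infty\leq1$, and let $r\leq1/2$. Applying \eqref{eq:decay} to translates of $a$ and $f$, we see that $w_{-2r^2}$ has mean oscillation at most $Cr^\alpha$ on every ball of radius $r$. Let $b$ be its mean on $B(0,r)$. Comparing means along a chain of overlapping balls, the mean of $|w_{-2r^2}-b|$ on $B(x,r)$ is at most $Cr^\alpha(1+|x|/r)$. By \eqref{eq:aronson},
\begin{equation}\label{eq:globalosc}
\osc_{Q_r}w\leq Cr^\alpha.
\end{equation}

Now let $u$ be a solution near $\overline{Q_1}$ with $|u|\leq1$, and extend $a$ by $I$. For $s\in(0,1)$ let $w$ be the global solution that equals $u_{-s^2}\mathbf 1_{B(0,1)}$ at time $-s^2$. Then $z:=u-w$, extended by zero to earlier times, is a solution in the interior of $Q_1$ with $|z|\leq2$. For a cut-off function $\eta$ supported inside $B(0,1)$, the energy inequality gives
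\[
\sup_t\int\eta^2z_t^2\,dx\leq Cs^2\norm{\nabla\eta}_\infty^2\,\sup_t\int_{\supp\eta}z_t^2\,dx.
\]
Apply this $j\geq2$ times with nested cut-offs and use local boundedness. We get $|z|\leq C_js^j$ on $Q_{1/2}$. By a dilation of \eqref{eq:globalosc},
\[
\osc_{Q_r}u\leq C(r/s)^\alpha+C_js^j\qquad\text{for }r\leq s/2.
\]
The choice $s=r^{1/j}$ gives $\osc_{Q_r}u\leq C_jr^{\alpha(1-1/j)}$ for small $r$. After translation and dilation this holds locally uniformly for every solution, and $j$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
In each case we verify \eqref{eq:decay}.

(i) Let $P=P_{-5,0}$, $\delta:=\me^{-24dK}$ and $R:=\me^{39dK}$. We first claim that for bounded $f$,
\begin{equation}\label{eq:onestep}
\osc_{B(0,1)}Pf\leq(1-\delta)\osc_{\R^d}f.
\end{equation}
We may assume that $0\leq f\leq1$ with $\osc f=1$. Replacing $f$ by $1-f$ if necessary, we may also assume that $S:=\{f\geq1/2\}$ has $\gamma_2(S)\geq1/2$. For $|x|\leq1$ the Cauchy--Schwarz inequality gives $\gamma_2(S-x)\geq\gamma_2(S)^2\me^{-|x|^2/2}\geq1/8$. So \eqref{eq:weak}, centred at $x$, gives $Pf(x)\geq\frac12\,8^{-4K}\me^{-14dK}\geq\delta$. This proves \eqref{eq:onestep}.

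For a bounded global solution $u$, put $\Omega(t,r):=\sup_x\osc_{B(x,r)}u_t$. Suppose $u$ starts before time $-5$, and let $\Omega:=\Omega(-5,R)$. Write $u_{-5}=f_1+f_2$, where $f_1$ is the truncation of $u_{-5}$ to the interval of values that it takes on $B(0,R)$. Then $\osc f_1\leq\Omega$, and $f_2=0$ on $B(0,R)$. For $|y|>R$, following the ray through $y$ gives
\[
|f_2(y)|\leq\Omega\,\Big\lceil\frac{|y|-R}{2R}\Big\rceil\leq\frac{\Omega|y|}R.
\]
By \eqref{eq:max}, for $|x|\leq1$,
\[
|Pf_2(x)|\leq\me^{10dK}(1+d\sigma)^{1/2}\,\Omega/R\leq\me^{13dK}\Omega/R\leq\delta\Omega/4.
\]
Hence $\osc_{B(0,1)}u_0\leq(1-\delta/2)\Omega$. By translation and dilation,
\[
\Omega(t,r)\leq(1-\delta/2)\,\Omega(t-5r^2,Rr).
\]
Take $u_t=P_{-1,t}f$, $t\in[-1/2,0]$ and $r\leq1/2$. Iterate $j$ times, where $j$ is the largest integer with $R^jr\leq1/2$. The total time used is at most $1/4$. We obtain $\Omega(t,r)\leq Cr^\alpha\norm f_\infty$ with
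\[
\alpha=\frac\delta{2\log R}=\frac{\me^{-24dK}}{78\,dK}\geq\me^{-29dK}.
\]
The same bound is trivial for $r>1/2$, and \eqref{eq:decay} follows.

(ii) Let $\delta:=\me^{-6m}/32$ and $p:=6\me^{3m}/\delta=192\,\me^{9m}$. Take $\tau$ and $P$ from Proposition~\ref{prop:hyper}. We claim that for bounded $f$,
\begin{equation}\label{eq:contraction}
\inf_b\norm{Pf-b}_{p,2\tau}\leq(1-\delta/2)\norm f_{p,2}.
\end{equation}
We may assume $\norm f_{p,2}=1$ and, after a change of sign, $\gamma_2(f\leq0)\geq1/2$. Write $f=f_1+f_2$, where $f_1$ is the truncation of $f$ to $[-1,1]$. Bernoulli's inequality gives $|f_2|\leq\frac2p|f|^{p/2}$. So by \eqref{eq:hyper},
\[
\norm{Pf_2}_{p,2\tau}\leq2\me^{3m}/p.
\]
Next, $\norm{1-f_1}_{1/2,\,2}\geq1/4$, so \eqref{eq:reverse} gives $\norm{1-Pf_1}_{-p,2\tau}\geq8\delta$. By Markov's inequality, the set $\{Pf_1>1-2\delta\}$ has $\gamma_{2\tau}$-measure at most $4^{-p}$. The function $|Pf_1+\delta|$ is at most $2$ on this set and at most $1-\delta$ elsewhere. Thus
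\[
\norm{Pf_1+\delta}_{p,2\tau}^p\leq(1-\delta)^p+2^{-p}\leq2(1-\delta)^p.
\]
Since $2^{1/p}\leq1+1/p$, we conclude that $\norm{Pf+\delta}_{p,2\tau}\leq1-\delta+3\me^{3m}/p=1-\delta/2$. This proves \eqref{eq:contraction}.

Put $\omega(t):=\inf_b\norm{P_{-1,t}f-b}_{p,2|t|}\leq\norm f_\infty$. Constants are solutions, so a dilation of \eqref{eq:contraction} gives $\omega(\tau t)\leq(1-\delta/2)\omega(t)$. Iterating, we obtain \eqref{eq:decay} with
\[
\alpha=\frac\delta{\log(1/\tau)}\geq\frac{\me^{-6m}}{96(6+9m)}\geq\me^{-7-8m}.
\]

(iii) Here $h\leq1/64$, so $K\leq5/4$. Let $v=2|t|$, and let $z_t$ be $P_{-1,t}f$ minus its $\gamma_v$-mean. Write $\norm\cdot$ for $\norm\cdot_{2,v}$. As in Lemma~\ref{lem:identity},
\[
\frac12\frac d{dt}\norm z^2=-\int\nabla z\cdot a\nabla z\,\gamma_v\,dx-\int z\,g\cdot(a-I)\nabla z\,\gamma_v\,dx.
\]
The argument for \eqref{eq:G} and the Poincar\'e inequality give
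\[
\norm{gz}^2\leq\frac{2d}v\norm z^2+4\norm{\nabla z}^2\leq6d\,\norm{\nabla z}^2.
\]
The operator norm of $a-I$ is at most $K-1$, and $(K-1)(1+\sqrt{6d})\leq(1+\sqrt6)\sqrt{Km}\leq4\sqrt m$. Therefore
\[
\frac d{dt}\norm z^2\leq-2(1-4\sqrt m)\norm{\nabla z}^2\leq-\frac{1-4\sqrt m}{|t|}\norm z^2,
\]
which gives \eqref{eq:decay} with $\alpha=1-4\sqrt m$.

Finally, if $K\geq5/4$ then $dK\leq25m$. If $K\leq5/4$ and $m\geq1/64$ then $7+8m\leq56\sqrt m+8m$. If $m\leq1/64$ then $1-4\sqrt m\geq\me^{-8\sqrt m}$. This proves the last assertion.
\end{proof}

\section{Upper Bound on the Exponent}\label{sec:upper}

In both examples below, the diffusion viewed in self-similar variables has two wells between which it rarely moves. An odd solution then loses its oscillation slowly.

\subsection{Homogeneous Elliptic Solutions}

Let $d\geq3$ and put
\[
n:=d-2,\qquad k:=\tfrac12(K-K^{-1}),\qquad A:=1+2k^2.
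\]
Note that $k^2=h+h^2/4$. Write $x=r\theta$ with $\theta$ on the unit sphere. Let $z:=\theta_d$, and let $w:=\nabla_Sz=e_d-z\theta$ be its spherical gradient. On $\{x_d>0\}$ define
\[
a:=\frac{\tilde a}{\sqrt{1+k^2}},\qquad
\tilde a:=I+2k^2\,\theta\otimes\theta+k\,(\theta\otimes w+w\otimes\theta).
\]
Extend $a$ by $a(\rho x)=\rho\,a(x)\rho$, where $\rho$ is the reflection in $\{x_d=0\}$.

Since $w\perp\theta$ and $|w|\leq1$, on a plane containing $\theta$ and $w$ the matrix $\tilde a$ is a convex combination of the two matrices $\big(\begin{smallmatrix}A&\pm k\\ \pm k&1\end{smallmatrix}\big)$. Each of these has eigenvalues $K\sqrt{1+k^2}$ and $K^{-1}\sqrt{1+k^2}$. On the orthogonal complement $\tilde a=I$. So $a$ satisfies Assumption~\ref{ass}.

Let $f$ be a function on the hemisphere $S_+=\{z>0\}$. Then
\[
\tilde a\nabla(r^\alpha f)=r^{\alpha-1}\big((A\alpha f+k\,w\cdot\nabla_Sf)\,\theta+\nabla_Sf+k\alpha fw\big).
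\]
Using $\Delta_Sz=-(d-1)z$, we find $\nabla\cdot(\tilde a\nabla(r^\alpha f))=r^{\alpha-2}L_\alpha f$, where
\begin{gather*}
L_\alpha f:=\Delta_Sf+b\,\nabla_Sz\cdot\nabla_Sf+\alpha Vf,\\
b:=(n+2\alpha)k,\qquad V:=(n+\alpha)A-(d-1)kz.
\end{gather*}
The operator $L_\alpha$ is symmetric for the measure $\me^{bz}d\theta$. The principal Dirichlet eigenvalue of $-L_\alpha$ on $S_+$ is
\[
E(\alpha):=\inf_{0\neq f\in H_0^1(S_+)}\frac{\int(|\nabla_Sf|^2-\alpha Vf^2)\,\me^{bz}d\theta}{\int f^2\me^{bz}d\theta}.
\]

\begin{lemma}\label{lem:eigen}
If $\alpha_*\in(0,1]$ and $E(\alpha_*)\leq0$, then $\aell(d,K)\leq\alpha_*$.
\end{lemma}

\begin{proof}
The function $E$ is continuous and $E(0)>0$, so $E(\alpha)=0$ for some $\alpha\in(0,\alpha_*]$. Let $f$ be the corresponding eigenfunction, and extend $u=r^\alpha f$ oddly in $x_d$. Both $u$ and the normal flux are continuous across $\{x_d=0\}$, so $u$ is a weak solution away from the origin. It lies in $H^1_{\mathrm{loc}}(\R^d)$ and a point has zero capacity, so it is a weak solution in $\R^d$. It is nonzero and homogeneous of degree $\alpha$, and hence has no larger H\"older exponent.
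\end{proof}

\begin{proposition}\label{prop:elliptic}
\begin{enumerate}[(i)]
\item If $d\geq3$ and $m\geq1536$, then $\aell(d,K)\leq\me^{-m/48}$.
\item There are absolute constants $d_0$ and $c_2>0$ such that $\aell(d,K)\leq1-c_2\min\{\sqrt m,1\}$ for all $d\geq d_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Under $\me^{bz}d\theta$, the variable $z\in(0,1)$ has density proportional to $\varpi(z):=(1-z^2)^{(n-1)/2}\me^{bz}$.

(i) Put $z_0:=\frac18\min\{k,1\}$ and $M:=nk\min\{k,1\}$. Since $n\geq d/3$ and $k\min\{k,1\}\geq h/2$, we have $M\geq m/6\geq256$. For every $\alpha\geq0$ and $z\in[0,3z_0]$,
\[
(\log\varpi)'(z)\geq nk-\tfrac43nz\geq nk/2.
\]
Hence $\int_0^{z_0}\varpi\leq\me^{-M/8}\int_{2z_0}^{3z_0}\varpi$. Also $V\geq nA-2nk\geq nA/4$, because $A\geq2\sqrt2\,k$. The test function $f=\min\{z/z_0,1\}$ therefore gives
\[
E(\alpha)\leq z_0^{-2}\me^{-M/8}-\alpha nA/4.
\]
As $nAz_0^2/4\geq M/256\geq1$, the right-hand side is nonpositive at $\alpha=\me^{-M/8}\leq\me^{-m/48}$. Now apply Lemma~\ref{lem:eigen}.

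(ii) The exponent $\aell$ is nonincreasing in $K$, and $k\sqrt d\geq\sqrt m$. So it suffices to show that $\aell\leq1-c_2k\sqrt d$ when $k\sqrt d\leq1$. Let $\alpha=1-\eta\in(0,1]$, so that $nk\leq b\leq dk\leq\sqrt d$. We use the test function $f=z$. Since $\alpha(n+\alpha)A\geq d-1-\eta d$,
\[
zL_\alpha z=bz(1-z^2)-(d-1)z^2+\alpha Vz^2\geq nkz-2dkz^3-\eta dz^2.
\]
Let $d\geq6$. As a function of $y=\sqrt d\,z$, the weight $\varpi$ is at most $\me^{y-y^2/4}$, and it is at least $1/2$ for $y\leq1$. So the first three moments of $y$ under the normalised weight are all $\simeq1$. The average of $zL_\alpha z$ is therefore at least
\[
c_3k\sqrt d-c_4k/\sqrt d-c_4\eta.
\]
This is nonnegative if $d\geq d_0$ and $\eta=c_2k\sqrt d$, with $d_0$ large and $c_2<1$ small. Integration by parts gives $E(1-\eta)\leq0$, and Lemma~\ref{lem:eigen} applies.
\end{proof}

\subsection{A Parabolic Solution in the Plane}

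For $d=2$ the drift $nk$ in the preceding example vanishes. We instead let an incompressible flow carry two discs of opposite sign into the origin, an idea used for supercritical drifts in \cite{SVZ13}. The flow is then absorbed into a symmetric matrix that depends on the solution. This device is familiar from the theory of quasiharmonic fields \cite{IS01}.

\begin{proposition}\label{prop:plane}
If $K\geq64$, then $\apar(2,K)\leq\me^{-K/64}$.
\end{proposition}

\begin{proof}
Let $\eps:=4/K$, and let $J$ be the rotation with $Je_1=e_2$. Fix $\chi\in C_c^\infty(\{|y_2|<\sqrt2\})$ that is odd in $y_1$, with $|\chi|\leq1$ and $\chi=1$ on $B(2e_1,1)$. For $t\in[-1,0)$ put $\Psi(t,x):=y_2\chi(y)$, where $y=x/\sqrt{|t|}$. Then $\Psi^2\leq2$.

Choose $f\in C_c^\infty(\R^2)$ that is odd in $x_1$, nonnegative for $x_1>0$, and at least $1$ on $B(2e_1,1)$. Let $u$ be the bounded classical solution on $[-1,0)\times\R^2$ of
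\begin{equation}\label{eq:drift}
\partial_tu=\nabla\cdot(\eps\nabla u+\Psi J\nabla u)=\eps\Delta u-J\nabla\Psi\cdot\nabla u,\qquad u_{-1}=f.
\end{equation}
By uniqueness $u$ is odd in $x_1$. By the maximum principle it is nonnegative for $x_1>0$.

Where $\nabla u\neq0$, put $e:=\nabla u/|\nabla u|$ and define, in the orthonormal basis $(e,Je)$,
\[
a:=\begin{pmatrix}\eps&\Psi\\ \Psi&(1+\Psi^2)/\eps\end{pmatrix}.
\]
Put $a:=I$ at all other points of $\R\times\R^2$. The displayed matrix has determinant $1$ and positive trace at most $4/\eps=K$, so Assumption~\ref{ass} holds. Moreover $a\nabla u=\eps\nabla u+\Psi J\nabla u$. Hence $u_t=P_{-1,t}f$ for these coefficients, and this formula extends $u$ to a solution of \eqref{eq:pde} for all $t>-1$.

Let $\lambda$ be the principal Dirichlet eigenvalue of $-\eps\Delta+\frac12y\cdot\nabla$ on the unit disc. Let $\phi$ be its eigenfunction, with $0<\phi\leq1$ in the open disc. The operator is symmetric for the weight $\me^{-|y|^2/(4\eps)}$, and the test function $\min\{1,2(1-|y|)\}$ gives
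\[
2\lambda\leq\frac{8\eps}{\me^{1/(16\eps)}-1}=\frac{32}{K(\me^{K/64}-1)}\leq\me^{-K/64}.
\]
The function $|t|^\lambda\phi(x/\sqrt{|t|})$ solves $\partial_tw=\eps\Delta w$ for $|x|<\sqrt{|t|}$. Put $\zeta(t):=2\sqrt{|t|}\,e_1$. On the moving disc $B(\zeta(t),\sqrt{|t|})$ we have $J\nabla\Psi=-e_1/\sqrt{|t|}=\dot\zeta(t)$. So
\[
\underline u(t,x):=|t|^\lambda\,\phi\Big(\frac{x-\zeta(t)}{\sqrt{|t|}}\Big)
\]
solves the equation in \eqref{eq:drift} there. We have $\underline u\leq u$ at $t=-1$ and on the boundary of the moving disc, and therefore throughout it. Consequently
\[
u(t,\zeta(t))-u(t,0)\geq\phi(0)|t|^\lambda,\qquad|\zeta(t)|=2|t|^{1/2}.
\]
Near $(0,0)$ the solution $u$ has no H\"older exponent larger than $2\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Recall that $\apar\leq\aell$. If $m\geq1536$, the claim follows from Proposition~\ref{prop:elliptic}(i) when $d\geq3$. When $d=2$ it follows from Proposition~\ref{prop:plane}, since $K\geq h=m/2$.

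If $m<1536$, it suffices to show that $\aell\leq\me^{-c\sqrt m}$. For $d\geq d_0$ this follows from Proposition~\ref{prop:elliptic}(ii). For $2\leq d<d_0$ we use the classical planar solution $|x|^{1/K-1}x_1$, whose coefficient matrix has radial eigenvalue $K$ and angular eigenvalue $K^{-1}$. Adding dummy variables gives $\aell(d,K)\leq1/K$. In this range $K$ is bounded by an absolute constant, so $\log K\geq(K-1)/K=\sqrt{h/K}\geq c\sqrt m$.
\end{proof}

\section{The Exponent in One Dimension}\label{sec:line}

Let $\beta$, $F$ and $\Phi$ be as in \eqref{eq:barenblatt}. The profile $F$ is a $C^2$ solution of
\[
2\mathcal M(F'')+yF'+\beta F=0.
\]
So $|F''|\leq C(1+|y|)(|F'|+F)$. Interpolation on intervals of length $C^{-1}(1+|y|)^{-1}$ then shows that $F'$ and $F''$ also have Gaussian decay. Integrating the equation and using $\mathcal M(z)\geq z$ gives $\beta\leq1$.

\begin{proof}[Proof of Theorem~\ref{thm:line}]
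Suppose first that $a$ is smooth with bounded derivatives, and let $u_t=P_{-1,t}f$. Then $\varrho:=\partial_xu$ solves $\partial_t\varrho=\partial_x^2(a\varrho)$. By Kato's inequality, $\partial_t|\varrho|\leq\partial_x^2(a|\varrho|)$ in distributions. Fix $t_0\in[-1/4,0]$, $x_0\in\R$ and $r\in(0,1]$. The function $\varphi(t,x):=\Phi(t_0+r^2-t,\,x-x_0)$ satisfies $\partial_t\varphi+a\,\partial_x^2\varphi\leq0$, so $\int|\varrho_t|\varphi_t\,dx$ is nonincreasing on $(-1,t_0]$. Averaging over $t\in[-3/4,-1/2]$ and applying Caccioppoli's inequality on unit intervals, we get
\[
r^{-\beta}\min_{[-1,1]}F\int_{x_0-r}^{x_0+r}|\partial_xu_{t_0}|\,dx
\leq4\int_{-3/4}^{-1/2}\int_\R|\partial_xu|\,\varphi\,dx\,dt\leq C\norm f_\infty.
\]
Thus $u_{t_0}$ is $\beta$-H\"older continuous with a constant independent of the smoothness of $a$. The bound passes to measurable $a$ by mollification, and it implies \eqref{eq:decay} with $\alpha=\beta$. Lemma~\ref{lem:local} gives $\apar(1,K)\geq\beta$.

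This argument uses only the inequality $\partial_\tau\Phi\geq\mathcal M(\partial_x^2\Phi)$ and the decay of the profile. Both also hold for $\tau^{-1/(2K^2)}\me^{-x^2/(4K\tau)}$, so $\apar(1,K)\geq K^{-2}$.

For the converse, let $t<0$ and set $a(t,x):=K$ if $\partial_x^2\Phi(-t,x)\geq0$ and $a(t,x):=K^{-1}$ otherwise. Set $a:=1$ for $t\geq0$. Then $w(t,x):=\partial_x\Phi(-t,x)$ is a weak solution of the adjoint equation $\partial_tw=-\partial_x(a\,\partial_xw)$ for $t<0$. Let $u_t:=P_{-1,t}\sgn$. For all $t\in[-1,0)$,
\[
\int u_tw_t\,dx=\int\sgn(x)F'(x)\,dx=-2F(0),\qquad\int w_t\,dx=0.
\]
Suppose $u$ is $\alpha$-H\"older continuous near $(0,0)$. As $u$ is bounded, the inequality $|u(t,x)-u(0,0)|\leq C(|x|+|t|^{1/2})^\alpha$ then holds on all of $[-1,0)\times\R$. Hence
\[
2F(0)=\Big|\int\big(u_t-u(0,0)\big)w_t\,dx\Big|\leq C|t|^{(\alpha-\beta)/2}.
\]
Letting $t\uparrow0$ gives $\alpha\leq\beta$.
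\end{proof}

\end{document}
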